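\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{problem}{Problem}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Dimension-free pinching for Einstein spaces]
{Dimension-free pinching for closed Einstein spaces and gaps in the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C24, 53C25, 53C21, 58J50}
\keywords{Einstein space, pinching, spectrum, Pontryagin class, Simon's conjecture}

\begin{abstract}
Let $(M^{n},g)$ be a closed Einstein space with normalized scalar curvature $R_0>0$, and let $\kappa_0$ be the minimum of its sectional curvature. We show that there is a constant $\eps_0>0$, independent of $n$, such that if $\kappa_0\ge(1-\eps_0)R_0$, then either $g$ has constant curvature or the first real Pontryagin class of $M$ is nonzero. In particular, every Einstein metric on a homotopy sphere with this lower curvature bound is round. No upper curvature bound is assumed, and the previously known pinching constant is $1-3/(n+2)$. As a consequence, when the first Pontryagin class vanishes, the gap in the spectrum of the Laplacian that follows Simon's gap has length at least a fixed multiple of $n\kappa_0$.
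\end{abstract}

\maketitle

\section{Introduction}

This paper studies how a lower bound for the sectional curvature restricts a closed Einstein space and its spectrum, uniformly in the dimension. Throughout, $(M^n,g)$ is closed and connected, $n\ge4$, and $\mathrm{Ric}=\rho g$ with $\rho>0$. We write $R_0=\rho/(n-1)$ for the normalized scalar curvature and $\kappa_0$ for the minimum of the sectional curvature.

Simon \cite{Sim} conjectured that the Laplacian of such a space has no eigenvalue between $n\kappa_0$ and $2(n+1)\kappa_0$. Guan and Guo confirmed this and found one more gap.

\begin{thmA}[Guan--Guo \cite{GG}]
If $\kappa_0>0$, then no eigenvalue of the Laplacian lies in $(n\kappa_0,\,2(n+1)\kappa_0)$ or in $(2(n+1)\kappa_0,\,2(n+2)\kappa_0)$. Moreover, unless $(M,g)$ is a round sphere, every positive eigenvalue satisfies
\begin{equation}\label{GG}
\lambda\ge\tfrac23\rho+\tfrac43(n+2)\kappa_0 .
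\end{equation}
\end{thmA}

Here \eqref{GG} is the first inequality of \cite[(4.4)]{GG}, combined with Obata's theorem. It converts every gap for the ratio $\kappa_0/R_0$ into a gap in the spectrum. The second interval in Theorem A arises in this way from the following result.

\begin{thmB}[Xu--Gu \cite{XG}]
If $\kappa_0\ge\bigl(1-\frac{3}{n+2}\bigr)R_0$, then the universal cover of $(M,g)$ is a round sphere or a complex projective space with a Fubini--Study metric.
\end{thmB}

The constant in Theorem B tends to $1$ as $n\to\infty$. This is why the second interval in Theorem A has length only $2\kappa_0$, while the first has length $(n+2)\kappa_0$. Because of $\mathbb{CP}^{n/2}$, the constant cannot be lowered for arbitrary manifolds. As far as we know, it has also remained the best one for Einstein metrics on spheres of large dimension. Spheres do carry many Einstein metrics \cite{Bo,BGK}, and Jensen's metrics on $\mathbb S^{4k+3}$ even have positive sectional curvature \cite{Zi}. This leads to the following question.

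\begin{problem}
Is there a constant $\delta<1$, independent of $n$, such that every Einstein metric on a sphere with $\kappa_0\ge\delta R_0$ is round?
\end{problem}

We recall the related results. Einstein spaces are locally symmetric if they have nonnegative curvature operator (Tachibana \cite{Ta}), nonnegative isotropic curvature (Brendle \cite{Br}), or $\frac{2(n-1)}3$-nonnegative curvature operator (Li--Petersen \cite{LP}). Li, Matinpour and Petersen \cite{LMP} determined the real cohomology under the pinching of Theorem B without the Einstein condition. For $n=4$, a classification under positive sectional curvature is given in \cite{OA}.

None of these results answers the Problem. To see the difficulty, let $I$ be the curvature tensor of the unit sphere and $R_{FS}$ that of $\mathbb{CP}^{n/2}$ with curvature in $[1,4]$. For $t>1$, the algebraic Einstein tensor $I+t(R_{FS}-I)$ has $\kappa_0=1$ and $R_0=1+3t/(n-1)$. So it satisfies $\kappa_0\ge\delta R_0$ for $t$ up to a multiple of $n$. Yet it has negative isotropic curvatures, its curvature operator has about $n^2/4$ negative eigenvalues, and the Bochner formula for the curvature tensor has the wrong sign on it.

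We answer the Problem affirmatively, under a much weaker topological assumption.

\begin{theorem}\label{main}
There is an absolute constant $\eps_0\in(0,1)$ with the following property. Let $(M^n,g)$ be a closed connected Einstein space with
\[
\kappa_0\ge(1-\eps_0)R_0>0 .
\]
If the first Pontryagin class $p_1(M)$ vanishes in $H^4(M;\mathbb R)$, then $(M,g)$ has constant sectional curvature.
\end{theorem}

The theorem applies whenever $b_4(M)=0$, and to all homotopy spheres. Thus no exotic sphere of any dimension carries an Einstein metric with this lower bound. By the diameter sphere theorem \cite{GS}, the assumption $p_1(M)=0$ may also be replaced by $\operatorname{diam}M>\pi/(2\sqrt{\kappa_0})$. It cannot be dropped, since $\kappa_0/R_0\to1$ for complex and quaternionic projective spaces.

The next result needs no topological assumption. Its first part says that, under the pinching above, the metric is close to being locally symmetric in the $L^2$ sense.

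\begin{theorem}\label{est}
Let $(M^n,g)$ be a closed connected Einstein space with $\rho>0$ and $\kappa_0\ge0$. Let $W$ be its Weyl tensor, and put $\eps=1-\kappa_0/R_0\in[0,1]$.
\begin{enumerate}
\item[(i)] With an absolute constant $C$,
\[
\int_M|\nabla\Rm|^2\le C\sqrt\eps\,\rho\int_M|W|^2 .
\]
\item[(ii)] If $\eps\le\eps_0$, then every eigenvalue of the Hodge Laplacian on $3$-forms is at least $\rho/4$.
\end{enumerate}
\end{theorem}

Combining Theorem \ref{main} with \eqref{GG}, we obtain a gap after Simon's whose length has the same order as the first eigenvalue of the sphere.

\begin{theorem}\label{gap}
Let $(M^n,g)$ be a closed connected Einstein space with $\kappa_0>0$ and $p_1(M)=0$ in $H^4(M;\mathbb R)$. Then the Laplacian has no eigenvalue $\lambda$ with
\[
2(n+1)\kappa_0<\lambda\le2(n+1)\kappa_0+\tfrac23\eps_0(n-1)\kappa_0 .
\]
\end{theorem}

The constant $\eps_0$ can be computed from the proof, but it is small and we have not optimized it. Theorem \ref{main} goes beyond Theorem B when $n+2>3/\eps_0$. We do not classify the pinched spaces with $p_1(M)\ne0$; we expect them to be covered by complex or quaternionic projective spaces.

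The central estimate is Lemma \ref{idem}. It says that the Weyl curvature operator $A$ satisfies $A^2\approx\rho A$ as a quadratic form on tensor fields, although this is far from true for the algebraic tensors above. The lemma uses the second Bianchi identity, and all its errors are measured in Sobolev norms whose constants do not depend on $n$. It yields the spectral gap on $3$-forms. On the other hand, if $W\neq0$, then the Pontryagin form is nonzero and almost coclosed, and the gap prevents it from being exact.

\section{Notations and formulae}

From now on $\kappa_0\ge0$, and we put
\[
\eps=1-\kappa_0/R_0,\qquad a=\eps\rho=\rho-(n-1)\kappa_0 .
\]
The letter $C$ denotes absolute constants. They depend neither on $M$ and $n$ nor on the rank of the tensors involved.

We use local orthonormal frames and sum over repeated indices; $J$ denotes a multi-index. For every tensor, forms included, $|\xi|^2$ is the sum of the squares of all components, and $\langle\ ,\ \rangle$ is the corresponding inner product. We write $(\ ,\ )$ and $\|\cdot\|$ for the $L^2$ inner product and norm. Further, $L=\nabla^*\nabla$ and $(\dv\xi)_J=\nabla_i\xi_{iJ}$. The sign of the curvature is fixed by $R_{ikjk}=\rho\delta_{ij}$, so that $[\nabla_i,\nabla_j]v_k=R_{ijkl}v_l$. With $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$, we have $\Rm=W+R_0I$. The tensor $W$ is divergence free and satisfies both Bianchi identities.

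An algebraic curvature tensor $S$ acts on $2$-tensors by
\[
(\mathring SX)_{ij}=S_{ikjl}X_{kl}.
\]
This operator is self-adjoint and commutes with transposition. If $X$ is skew, then $(\mathring SX)_{ij}=\frac12S_{ijkl}X_{kl}$. We have $\mathring IX=(\operatorname{tr}X)g-X^{t}$, so $\mathring I$ has operator norm $n-1$. We put
\[
A=\mathring W,\qquad \mathring R=A+R_0\mathring I .
\]
Thus $\mathring R-A$ has operator norm $\rho$. For a tensor $\xi$ of higher rank, $A_{st}\xi$ and $\mathring R_{st}\xi$ denote these operators applied to the slots $s$ and $t$. Once three slots have been specified, $\bA$ denotes the sum of the three operators $A_{st}$ belonging to them.

We shall also use the following contractions, which are adjoint to each other:
\[
(Bv)_{jklJ}=W_{ijkl}v_{iJ},\qquad (B^*Y)_{iJ}=W_{ijkl}Y_{jklJ}.
\]
The symmetries of $W$ permute its four slots transitively. Hence any contraction of one index of $W$ with one index of $v$ has the form $\pm Bv$, after reordering slots. Likewise, any contraction of three indices of $W$ with three indices of $Y$ has the form $\pm B^*Y$. Reordering slots changes none of the norms of $v$ or $Y$ used below. In estimates we therefore write $Bv$ and $B^*Y$ for all such contractions.

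Hamilton's formula for the Laplacian of the curvature of an Einstein metric (see \cite{Br}), with the constant curvature part split off as in \cite{BW}, reads
\begin{equation}\label{LW}
(LW+2\rho W)_{ijkl}=W_{ijpq}W_{klpq}+2W_{ipkq}W_{jplq}-2W_{iplq}W_{jpkq}.
\end{equation}
The three terms on the right are $2A_{34}W$, $2A_{24}W$ and $2A_{23}W$. So, with $\bA$ acting on the last three slots,
\begin{equation}\label{LW2}
(L+2\rho)W=2\bA W .
\end{equation}
The Weitzenb\"ock formula on $3$-forms is
\begin{equation}\label{hodge}
\Delta_H=L+3\rho-2\sum_{s<t}\mathring R_{st}=L+3(n-3)R_0-2\bA .
\end{equation}

For a tensor field $\xi$ of rank $r$, two integrations by parts and the Ricci identity give
\begin{equation}\label{div}
\|\dv\xi\|^2=\int_M\nabla_j\xi_{iJ}\nabla_i\xi_{jJ}+\rho\|\xi\|^2-\sum_{t=2}^r(\mathring R_{1t}\xi,\xi).
\end{equation}
Since $\dv\Rm=0$, we also have
\[
\int_M\langle\nabla_i\nabla_j\xi,[\nabla_i,\nabla_j]\xi\rangle=\sum_{t=2}^{r+1}(\mathring R_{1t}\nabla\xi,\nabla\xi),
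\]
where the first slot of $\nabla\xi$ is the derivative. Applying \eqref{div} to $\nabla\xi$ therefore yields
\begin{equation}\label{hess}
\|L\xi\|^2=\|\nabla^2\xi\|^2+\rho\|\nabla\xi\|^2-2\sum_{t=2}^{r+1}(\mathring R_{1t}\nabla\xi,\nabla\xi).
\end{equation}

Finally, we introduce Sobolev norms depending on a parameter $m\ge\rho$. For a tensor field $\xi$ of rank $r$, put
\[
m_r=2^rm,\qquad \cL\xi=L\xi+m_r\xi,\qquad \|\xi\|_1^2=(\cL\xi,\xi),\qquad \|\xi\|_2=\|\cL\xi\|.
\]
In $\|\nabla\xi\|_1$ the constant is thus $m_{r+1}$. We have $m_r\ge r\rho$, $m_r\geq a$, and
\begin{equation}\label{scale}
m_r\|\xi\|^2\le\|\xi\|_1^2\le m_r^{-1}\|\xi\|_2^2 .
\end{equation}
We say that \emph{condition $(P_m)$} holds if
\[
|(A_{st}\xi,\xi)|\le\frac1{4r}\|\xi\|_1^2
\]
for every $r\ge2$, every smooth tensor field $\xi$ of rank $r$, and all slots $s\ne t$.

\section{Some lemmas}

The first lemma is algebraic. Part (i) is a standard estimate; compare \cite[12.71]{Be}. Part (ii) is proved by averaging over directions, a device used with sectional curvature bounds by Gray \cite{Gr} and in \cite{LMP}.

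\begin{lemma}\label{alg}
At every point of $M$ the following hold.
\begin{enumerate}
\item[(i)] $|AX|\le2a|X|$ for every symmetric $2$-tensor $X$.
\item[(ii)] For a tensor $Y$ of rank at least $3$, put
\[
U_{pijJ}=\tfrac13\,(Y_{ipjJ}+Y_{jpiJ}-Y_{ijpJ}-Y_{jipJ}).
\]
Then $|B^*Y|^2\le6a\langle A_{12}U,U\rangle+Ca^2|U|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tensor $S=\Rm-\kappa_0I=W+\frac a{n-1}I$ has nonnegative sectional curvature, and its Ricci tensor is $ag$.

(i) If $X$ is diagonal with entries $x_i$, then
\[
|\langle\mathring SX,X\rangle|=\Bigl|\sum_{i,k}S_{ikik}x_ix_k\Bigr|\le\sum_{i,k}S_{ikik}\frac{x_i^2+x_k^2}2=a|X|^2 .
\]
So $\mathring S$ has norm at most $a$ on symmetric tensors. Since $\frac a{n-1}\mathring I$ has norm $a$, (i) follows.

(ii) By summing over $J$, we may assume that $Y$ has rank $3$. The tensor $U_{pij}$ is symmetric in $i,j$, and the first Bianchi identity gives
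\[
(B^*Y)_q=W_{qipj}Y_{ipj}=W_{qipj}U_{pij}.
\]
Let $v$ be a unit vector and $z$ a standard Gaussian vector in the tangent space. Define a random vector $u$ by $u_p=U_{pij}(z_iz_j-\delta_{ij})$. The bilinear form $S_z(x,y)=S(x,z,y,z)$ is positive semidefinite. Hence
\begin{equation}\label{CS}
\bigl(\E S_z(v,u)\bigr)^2\le\E S_z(v,v)\cdot\E S_z(u,u).
\end{equation}
Wick's formula gives $\E S_z(v,v)=a$, $\ \E S_z(v,u)=2v_qS_{qipj}U_{pij}$, and
\[
\E S_z(u,u)=2a|U|^2+4S_{piqj}\,(U_{pik}U_{qjk}+U_{pjk}U_{qik}).
\]
Fix $k$, let $X_{pi}=U_{pik}$, and let $X^+$ and $X^-$ be the symmetric and skew parts of $X$. Then
\begin{align*}
S_{piqj}X_{pi}X_{qj}&=2\langle\mathring SX^-,X^-\rangle,\\
S_{piqj}X_{pj}X_{qi}&=\langle\mathring SX^-,X^-\rangle-\langle\mathring SX^+,X^+\rangle .
\end{align*}
On skew tensors $\mathring S=A+\frac a{n-1}$. By (i) and its proof, the sum of the two expressions is therefore at most $3\langle AX,X\rangle+Ca|X|^2$. Summing over $k$ and using \eqref{CS}, we obtain
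\[
(v_qS_{qipj}U_{pij})^2\le3a\langle A_{12}U,U\rangle+Ca^2|U|^2 .
\]
Also $|v_qI_{qipj}U_{pij}|=|v_pU_{pii}-v_jU_{iij}|\le2\sqrt n\,|U|$. As $W=S-\frac a{n-1}I$ and $v$ is an arbitrary unit vector, (ii) follows.
\end{proof}

The next three lemmas assume $(P_m)$. Lemma \ref{boot} will then show that $(P_m)$ always holds with $m$ an absolute multiple of $\rho$.

\begin{lemma}\label{ell}
Suppose that $m\ge\rho$ and $(P_m)$ holds. Then every tensor field $\xi$ of rank $r\ge1$ satisfies
\[
\|\dv\xi\|\le2\|\xi\|_1,\qquad\|\nabla\xi\|_1\le2\|\xi\|_2 .
\]
\end{lemma}

\begin{proof}
By \eqref{div} and $(P_m)$,
\[
\|\dv\xi\|^2\le\|\nabla\xi\|^2+r\rho\|\xi\|^2+\tfrac14\|\xi\|_1^2\le\tfrac54\|\xi\|_1^2 .
\]
By \eqref{hess} and $(P_m)$,
\[
\|\nabla^2\xi\|^2\le\|L\xi\|^2+2r\rho\|\nabla\xi\|^2+\tfrac12\|\nabla\xi\|_1^2 .
\]
Adding $m_{r+1}\|\nabla\xi\|^2$ to both sides, we find
\[
\tfrac12\|\nabla\xi\|_1^2\le\|L\xi\|^2+4m_r\|\nabla\xi\|^2\le2\|\xi\|_2^2 .\qedhere
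\]
\end{proof}

\begin{lemma}\label{contr}
Suppose that $m\ge\rho$ and $(P_m)$ holds. Then, for all tensor fields $Y$ of rank at least $3$ and $v$ of rank at least $1$,
\[
\|B^*Y\|\le C\sqrt a\,\|Y\|_1,\qquad\|Bv\|\le C\sqrt a\,\|v\|_1 .
\]
\end{lemma}

\begin{proof}
The tensor $U$ of Lemma \ref{alg} satisfies $\|U\|_1\le\frac43\|Y\|_1$. So the first inequality follows by integrating Lemma \ref{alg}(ii) and using $(P_m)$ and $a\le m$.

For the second, let $N_r$ be the supremum of $\|Bv\|/\|v\|_1$ over nonzero fields of rank $r$, and let $N=\sup_{r\geq1}N_r$. Then $N\le m^{-1/2}\max|W|<\infty$. Fix $r$ with $N_r>0$. The operator $\cL^{-1/2}B^*B\cL^{-1/2}$ is compact and self-adjoint. By elliptic regularity there is therefore a smooth field $v\neq0$ of rank $r$ with
\begin{equation}\label{maxv}
B^*Bv=N_r^2\,\cL v .
\end{equation}
Put $Z=Bv$. By \eqref{LW2}, with $\bA$ acting on the first three slots of $Z$,
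\[
(LZ)_{jklJ}=(2\bA Z-2\rho Z+BLv)_{jklJ}-2\nabla_pW_{ijkl}\nabla_pv_{iJ}.
\]
We take the inner product with $Z$ and, in the last term, move the derivative off $W$. This gives
\[
\|\nabla Z\|^2=2(\bA Z,Z)-2\rho\|Z\|^2-(Lv,B^*Z)+2\int_MW_{ijkl}\nabla_pv_{iJ}\nabla_pZ_{jklJ}.
\]
The terms are estimated as follows.
\begin{itemize}
\item Since $Z$ has rank at least $3$, $(P_m)$ gives $2(\bA Z,Z)\le\frac12\|Z\|_1^2$.
\item By \eqref{maxv}, $(Lv,B^*Z)=N_r^2(Lv,\cL v)\ge0$.
\item By Lemma \ref{ell}, the last term is at most
\[
2N\|\nabla v\|_1\|\nabla Z\|\le4N\|v\|_2\|Z\|_1 .
\]
\end{itemize}
Moreover, $m_{r+2}\|Z\|^2\le4m_rN^2\|v\|_1^2\le4N^2\|v\|_2^2$ by \eqref{scale}. Altogether,
\[
\tfrac12\|Z\|_1^2\le4N\|v\|_2\|Z\|_1+4N^2\|v\|_2^2,
\]
so that $\|Z\|_1\le9N\|v\|_2$. Now \eqref{maxv} and the first inequality of the lemma give
\[
N_r^2\|v\|_2=\|B^*Z\|\le C\sqrt a\,N\|v\|_2 .
\]
Taking the supremum over $r$, we get $N^2\le C\sqrt a\,N$, which is the assertion.
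\end{proof}

\begin{lemma}\label{idem}
Suppose that $m\ge\rho$ and $(P_m)$ holds. Then, for every tensor field $\xi$ of rank $r\ge2$ and all slots $s\neq t$,
\begin{equation}\label{key}
\Bigl|\,\|A_{st}\xi\|^2-\rho\,(A_{st}\xi,\xi)\Bigr|\le C\sqrt{\frac a{m_r}}\;\|\xi\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may take $(s,t)=(1,2)$, and we write $A$ for $A_{12}$. The decomposition into parts symmetric and skew in the first two slots is orthogonal, and it is preserved by $A$ and $L$. So the two parts may be treated separately. For the symmetric part, Lemma \ref{alg}(i) bounds the left side of \eqref{key} by $6a\rho\|\xi\|^2\le6(a/m_r)\|\xi\|_2^2$.

Now let $\xi$ be skew in the first two slots. We multiply \eqref{LW} by $\frac14\xi_{ijJ}\xi_{klJ}$ and integrate. Since $(A\xi)_{ijJ}=\frac12W_{ijkl}\xi_{klJ}$, the result is
\begin{equation}\label{test}
\begin{aligned}
\|A\xi\|^2-\rho(A\xi,\xi)={}&\frac12\int_M\nabla_pW_{ijkl}\,\xi_{ijJ}\nabla_p\xi_{klJ}\\
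&-\int_M(W_{ipkq}\xi_{ijJ})(W_{jplq}\xi_{klJ}).
\end{aligned}
\end{equation}
Both factors in the last integral have the form $B\xi$. By Lemma \ref{contr}, the absolute value of that integral is at most $Ca\|\xi\|_1^2$.

For the first integral, the second Bianchi identity and the skew symmetry of $\xi$ give
\[
\tfrac12\nabla_pW_{ijkl}\,\xi_{ijJ}=-\nabla_iW_{jpkl}\,\xi_{ijJ}.
\]
After an integration by parts, the first term on the right of \eqref{test} becomes
\[
\int_M(\nabla_i\xi_{ijJ})(W_{jpkl}\nabla_p\xi_{klJ})+\int_M(W_{jpkl}\xi_{ijJ})\,\nabla_i\nabla_p\xi_{klJ}.
\]
By Lemmas \ref{ell} and \ref{contr}, its absolute value is at most
\[
\|\dv\xi\|\,\|B^*\nabla\xi\|+\|B\xi\|\,\|\nabla^2\xi\|\le C\sqrt a\,\|\xi\|_1\|\xi\|_2 .
\]
Now \eqref{key} follows from \eqref{scale} and $a\le m_r$.
\end{proof}

\begin{lemma}\label{boot}
There is an absolute constant $\Lambda\ge1$ such that $(P_m)$ holds for $m=\Lambda\rho$.
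\end{lemma}

\begin{proof}
Suppose that $m\ge\rho$ and $(P_m)$ holds. Fix $r\ge2$, and let $\tau$ be the supremum of $|(A_{12}\xi,\xi)|/\|\xi\|_1^2$ over nonzero fields of rank $r$. If $\tau>0$, then, as in the proof of Lemma \ref{contr}, there is a smooth $\xi\ne0$ with $A_{12}\xi=\pm\tau\cL\xi$. Inserting it into \eqref{key} and using \eqref{scale}, we get
\[
\tau^2\le\frac{\rho}{m_r}\,\tau+C\sqrt{\frac a{m_r}} .
\]
Since $a\le\rho\le m_r$, it follows that
\[
\tau\le C_1(\rho/m)^{1/4}\,2^{-r/4}
\]
with an absolute constant $C_1$. Choose $\Lambda\ge1$ so that $C_1\Lambda^{-1/4}2^{-r/4}\le\frac1{8r}$ for all $r\geq2$. If $m\ge2\Lambda\rho$, then $\tau\le\frac1{8r}$ for every $r$. Replacing $m$ by $m/2$ decreases $\|\xi\|_1^2$ by a factor of at most $2$. Hence
\[
(P_m)\ \Longrightarrow\ (P_{m/2})\qquad\text{whenever } m\ge2\Lambda\rho .
\]
Finally, $(P_m)$ holds for $m\ge2\max|W|$, because $|A\xi|\le|W||\xi|$ and $2^r\geq2r$. We start from $m=2^j\Lambda\rho$ with $j$ large and halve $m$ a total of $j$ times.
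\end{proof}

From now on $m=\Lambda\rho$. Thus Lemmas \ref{ell}--\ref{idem} hold on every closed Einstein space with $\rho>0$ and $\kappa_0\ge0$. For tensor fields of rank at most $4$ we have
\begin{equation}\label{equiv}
\|\xi\|_2\le C\|(L+\rho)\xi\|,\qquad a\|\xi\|_1^2\le\eps\|\xi\|_2^2 .
\end{equation}

\begin{lemma}\label{three}
Let $\xi$ be a tensor field of rank $3$ or $4$, and let $\bA$ act on any three of its slots. Then
\[
\bigl|\,\|\bA\xi\|^2-\rho\,(\bA\xi,\xi)\bigr|\le C\sqrt\eps\,\|(L+\rho)\xi\|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{idem} and \eqref{equiv}, it suffices to estimate the cross terms in $\|\bA\xi\|^2$. In each of them the two pairs of slots have exactly one slot in common. After reordering slots, such a term is the integral of
\begin{align*}
\langle A_{12}\xi,A_{13}\xi\rangle&=(W_{ipjq}\xi_{pqkJ})(W_{iskt}\xi_{sjtJ})\\
&=(W_{ipjq}\xi_{sjtJ})(W_{iskt}\xi_{pqkJ}).
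\end{align*}
In the last expression both factors have the form $B\xi$. By Lemma \ref{contr} and \eqref{equiv}, the integral is at most $C\eps\|(L+\rho)\xi\|^2$ in absolute value.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{est} and \ref{gap}}

We prove Theorem \ref{est} first. The constant $\eps_0$ will be decreased finitely many times, each time to an absolute constant.

\begin{proof}[Proof of Theorem \ref{est}]
(i) Note that $\nabla\Rm=\nabla W$. By \eqref{LW2},
\begin{align*}
4\bigl(\|\bA W\|^2-\rho(\bA W,W)\bigr)&=((L+2\rho)W,LW)\\
&=\|LW\|^2+2\rho\|\nabla W\|^2 .
\end{align*}
Call this quantity $D$. Lemma \ref{three} gives
\[
D\le C_2\sqrt\eps\,\bigl(D+\rho^2\|W\|^2\bigr)
\]
with an absolute constant $C_2$. If $C_2\sqrt\eps\le\frac12$, this proves (i). Otherwise $\eps$ is bounded below by an absolute constant. In that case \eqref{LW2} and $(P_m)$ give
\[
\|\nabla W\|^2\le2(\bA W,W)\le\tfrac38\bigl(\|\nabla W\|^2+16\Lambda\rho\|W\|^2\bigr),
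\]
and (i) follows again.

(ii) Suppose first that $n\le12$. The sectional curvatures of $\Rm-\kappa_0I$ lie in $[0,a]$, so $|W|\le Ca$ by polarization. Then \eqref{LW2} gives $2\rho\|W\|^2\le C\eps\rho\|W\|^2$. Hence $W=0$ if $\eps_0$ is small, and \eqref{hodge} shows that $\Delta_H\ge3(n-3)R_0\ge\rho$.

Now let $n\ge13$, so that $3(n-3)R_0\ge\frac52\rho$. Suppose that $\eta\neq0$ is a $3$-form with $\Delta_H\eta=\lambda\eta$ and $\lambda<\rho/4$. By \eqref{hodge},
\[
2\bA\eta=(L+b)\eta,\qquad b=3(n-3)R_0-\lambda>\tfrac94\rho .
\]
Expanding $\eta$ in eigenforms of $L$, we obtain
\begin{align*}
4\bigl(\|\bA\eta\|^2-\rho(\bA\eta,\eta)\bigr)&=\bigl((L+b)\eta,(L+b-2\rho)\eta\bigr)\\
&\ge\tfrac14\|(L+\rho)\eta\|^2 .
\end{align*}
For small $\eps_0$ this contradicts Lemma \ref{three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\eps\le\eps_0\le\frac18$ and that $W$ does not vanish identically. Define
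\[
T_{ijkl}=W_{ijpq}W_{klpq},\qquad \Omega_{ijkl}=T_{ijkl}+T_{iklj}+T_{iljk}.
\]
Then $\Omega$ is a $4$-form. We have
\[
R_{ijpq}R_{klpq}=T_{ijkl}+4R_0W_{ijkl}+2R_0^2I_{ijkl},
\]
and the last two terms disappear in the cyclic sum. So $\Omega$ is a nonzero constant multiple of the first Pontryagin form, a fact that goes back to Avez \cite{Av}. In particular $\Omega$ is closed, and it is exact if $p_1(M)=0$ in $H^4(M;\mathbb R)$. We shall show that it is not exact.

\emph{Step 1. We have $\|W\|_2\le C\|T\|$.}
The tensors $W_{ipkq}W_{jplq}$ and $W_{iplq}W_{jpkq}$ in \eqref{LW} are reorderings of the matrix of $A^2$. The restriction of $A^2$ to skew tensors has matrix $T/4$. By Lemma \ref{alg}(i) and $\operatorname{tr}A^2=|W|^2$, its restriction to symmetric tensors has Hilbert--Schmidt norm at most $2a|W|$. Hence \eqref{LW} gives
\[
|(L+2\rho)W|\le2|T|+8a|W| .
\]
Since $8a\|W\|\le\rho\|W\|\le\frac12\|(L+2\rho)W\|$, we obtain $\|(L+2\rho)W\|\le4\|T\|$. The claim follows from \eqref{equiv}. In particular, $\|T\|>0$.

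\emph{Step 2. We have $\|\Omega\|\ge\|T\|$.}
Indeed, $|\Omega|^2=3|T|^2+6T_{ijkl}T_{iklj}$, and
\[
T_{ijkl}T_{iklj}=(W_{ijpq}W_{ikst})(W_{klpq}W_{ljst}).
\]
Both factors on the right have the form $BW$. By Lemma \ref{contr}, \eqref{equiv} and Step 1,
\[
\|BW\|^2\le Ca\|W\|_1^2\le C\eps\|T\|^2 .
\]
So $\|\Omega\|^2\ge(3-C\eps)\|T\|^2\ge\|T\|^2$ if $\eps_0$ is small.

\emph{Step 3. We have $\|\dv\Omega\|^2\le C\eps\rho\|\Omega\|^2$.}
Since $\dv W=0$, the component $(\dv\Omega)_{jkl}$ is the cyclic sum over $j,k,l$ of
\[
W_{ijpq}\nabla_iW_{klpq}.
\]
Here three indices of $W$ are contracted with $\nabla W$, so this tensor has the form $B^*\nabla W$. Lemmas \ref{ell} and \ref{contr}, together with Steps 1 and 2, give
\[
\|\dv\Omega\|\le C\sqrt a\,\|\nabla W\|_1\le C\sqrt a\,\|W\|_2\le C\sqrt a\,\|\Omega\| .
\]

Now suppose that $\Omega$ is exact. Every eigenvalue of $\Delta_H$ on exact $4$-forms is also an eigenvalue on $3$-forms. With our norms, $(\Delta_H\Omega,\Omega)=4\|\dv\Omega\|^2$, because $d\Omega=0$. Hence Theorem \ref{est}(ii) and Step 3 give
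\[
\frac\rho4\|\Omega\|^2\le(\Delta_H\Omega,\Omega)\le C\eps\rho\|\Omega\|^2 .
\]
As $\Omega\ne0$, this is impossible for small $\eps_0$. Therefore $p_1(M)=0$ forces $W=0$, and $(M,g)$ has constant sectional curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
If $(M,g)$ has constant curvature, its eigenvalues are among the numbers $k(k+n-1)\kappa_0$, $k\ge0$. The value following $2(n+1)\kappa_0$ is $3(n+2)\kappa_0$, which lies above the stated interval.

Otherwise, Theorem \ref{main} gives $\kappa_0<(1-\eps_0)R_0$, and so $\rho>(1+\eps_0)(n-1)\kappa_0$. By \eqref{GG}, every positive eigenvalue then satisfies
\begin{align*}
\lambda&>\tfrac23(1+\eps_0)(n-1)\kappa_0+\tfrac43(n+2)\kappa_0\\
&=2(n+1)\kappa_0+\tfrac23\eps_0(n-1)\kappa_0 .\qedhere
\end{align*}
\end{proof}

\end{document}
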